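\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\I}{{\mathbf I}}
\newcommand{\Fill}{\operatorname{Fillvol}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\asrk}{\operatorname{asrk}}
\newcommand{\rstr}{\mathbin{\llcorner}}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Linear isoperimetric inequalities and the asymptotic rank]{Linear isoperimetric inequalities\\ at and above the asymptotic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

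\begin{abstract}
We prove Gromov's conjecture that a proper cocompact Hadamard space admits a linear isoperimetric inequality for cycles of dimension at least its Euclidean rank. One step of the proof shows that Hadamard spaces of bounded geometry, and hence all ${\rm CAT}(0)$ groups, have property A. For general quasiconvex spaces with cone type inequalities, where the linear inequality can fail, we improve Wenger's sub-Euclidean inequality to one which is linear up to a power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

In a Hadamard space, that is, a complete ${\rm CAT}(0)$-space, every $k$-cycle of volume $r$ bounds a chain of volume at most $Dr^{(k+1)/k}$, see \cite{Gro83, Wen05}. Gromov conjectured in \cite[6.B$_2$]{Gro93} that, for proper cocompact spaces, the exponent drops to $1$ as soon as $k$ reaches the Euclidean rank, the largest dimension of an isometrically embedded Euclidean space. In this article we prove this conjecture.

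We work with the groups $\I_k(X)$ of integral currents \cite{AK} in a complete metric space $X$. For $k\geq 1$ and a cycle $T\in\I_k(X)$, let $\Fill(T)$ be the infimum of the masses $\M(V)$ of all $V\in\I_{k+1}(X)$ with $\bdry V=T$, and set
\[
 \FV_{k+1}(r):=\sup\{\Fill(T): T\in\I_k(X),\ \bdry T=0,\ \M(T)\leq r\}.
\]
A bound $\FV_{k+1}(r)\leq Dr^{(k+1)/k}$ is an isoperimetric inequality of Euclidean type for $\I_k(X)$. A bound $\Fill(T)\leq D\diam(\spt T)\M(T)$ for all $k$-cycles of bounded support is a cone type inequality. The space is quasiconvex if, for some $Q$, any two points $x,y$ are joined by a curve of length at most $Qd(x,y)$.

The asymptotic rank $\asrk(X)$, as defined by Wenger \cite{Wen11}, is the supremum of all $n$ such that some Gromov-Hausdorff limit of rescaled subsets $(Z_i,r_i^{-1}d)$ of $X$, with $r_i\to\infty$, contains a biLipschitz copy of a compact subset of $\R^n$ of positive measure. By results of Kleiner \cite{Kle}, it equals the Euclidean rank if $X$ is a proper cocompact Hadamard space, see \cite[Section 3]{Wen11}. The main theorem of \cite{Wen11} states that if $X$ is complete and quasiconvex, admits cone type inequalities for $\I_1(X),\dots,\I_k(X)$, and $k\geq\asrk(X)$, then
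\begin{equation}\label{eq:subeucl}
 \lim_{r\to\infty} r^{-\frac{k+1}{k}}\FV_{k+1}(r)=0.
\end{equation}
Our main result replaces \eqref{eq:subeucl} by the conjectured bound.

\begin{thm}\label{thm:main}
Let $X$ be a proper cocompact Hadamard space and let $k\geq1$ be at least the Euclidean rank of $X$. Then there exists $C$ such that
\[
 \Fill(T)\leq C\,\M(T)
\]
for every $T\in\I_k(X)$ with $\bdry T=0$.
\end{thm}

Below the rank, $\FV_{k+1}(r)$ grows like $r^{(k+1)/k}$ by \cite{Wen11}, so the range of $k$ cannot be enlarged.

Linear inequalities were known for hyperbolic groups \cite{Lang}, symmetric spaces of non-compact type \cite{Gro93, Leu}, homogeneous Hadamard manifolds \cite{Isl}, and for cycles of controlled density \cite{GL}. In asymptotic rank two, exponents arbitrarily close to $1$ were obtained by Dru\c{t}u, Lang, Papasoglu and Stadler \cite{DLPS} for surfaces of bounded genus, and by Lang, Stadler and Urech \cite{LSU} for cycles in Hadamard spaces of finite asymptotic Nagata dimension. The closest earlier result is due to Peteranderl \cite{Pet}, who proved the linear inequality for all $k\geq\asrk(X)$ in Hadamard spaces of finite asymptotic Nagata dimension. This does not cover Theorem~\ref{thm:main}: even finiteness of the asymptotic dimension is open for ${\rm CAT}(0)$ groups, see \cite{BCGO2}.

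We use a weaker condition, introduced under the name ${\rm ULA}_\mu$ in \cite{BNSWW}. Here and below, $B(E,r)$ is the closed $r$-neighborhood of $E$.

\begin{defn}\label{def:ula}
A metric space $X$ is uniformly locally amenable if for all $r,\eps>0$ there exists $s>0$ such that every finitely supported finite measure $\mu\neq0$ on $X$ admits a set $E\subset X$ with
\[
 \diam E\leq s\quad\text{and}\quad \mu(B(E,r))<(1+\eps)\mu(E).
\]
\end{defn}

We say that $X$ has bounded geometry if, for some $r_0>0$ and every $R$, the $r_0$-separated subsets of balls of radius $R$ have uniformly bounded cardinality. Proper cocompact spaces have bounded geometry. Theorem~\ref{thm:main} therefore follows from the next two theorems.

\begin{thm}\label{thm:linear}
Let $X$ be a uniformly locally amenable Hadamard space and let $k\geq\max\{1,\asrk(X)\}$. Then there exists $C$ such that $\FV_{k+1}(r)\leq Cr$ for all $r\geq0$.
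\end{thm}

\begin{thm}\label{thm:A}
Every Hadamard space of bounded geometry has property A and is uniformly locally amenable.
\end{thm}

Spaces of finite asymptotic dimension are uniformly locally amenable (Lemma~\ref{lem:asdim}), so Theorem~\ref{thm:linear} also contains the result of \cite{Pet} quoted above. Property A is due to Yu \cite{Yu} and is recalled in Section~\ref{sec:A}. By Theorem~\ref{thm:A} it holds for every group acting geometrically on a proper ${\rm CAT}(0)$-space. This was an open problem as well, see \cite{BCGO1}.

Some hypothesis besides the rank is needed in Theorem~\ref{thm:linear}. For each $k\geq2$, Stadler \cite{Sta} constructed a proper Hadamard space of asymptotic rank $k$ with $\FV_{k+1}(r)\geq cr\log r$ for large $r$. Our last result shows that, in the full generality of Wenger's theorem, the loss is at most a power of the logarithm.

\begin{thm}\label{thm:log}
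Let $X$ be a complete quasiconvex metric space which admits isoperimetric inequalities of Euclidean type for $\I_1(X),\dots,\I_k(X)$ and satisfies \eqref{eq:subeucl}. Then for every $\delta>0$ there exists $C$ such that
\[
 \FV_{k+1}(r)\leq Cr(\log r)^{2k+1+\delta}\quad\text{for all $r\geq2$.}
\]
In particular, this holds if $X$ is complete and quasiconvex, admits cone type inequalities for $\I_1(X),\dots,\I_k(X)$, and $k\geq\asrk(X)$.
\end{thm}

For $k=2$, a bound $r^{1+\delta}$ was obtained by Papasoglu \cite{Pap} for simplicial complexes whose extremal cycles have bounded genus. We do not determine the optimal power of the logarithm. By Stadler's example it is at least $1$ when $k\geq2$.

We prove Theorem~\ref{thm:A} in Section~\ref{sec:A} and Theorem~\ref{thm:linear} in Section~\ref{sec:linear}. Neither proof uses \eqref{eq:subeucl}. Sections~\ref{sec:deformation} and~\ref{sec:log} are independent of these two sections and contain the proof of Theorem~\ref{thm:log}.

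\section{Preliminaries}

\subsection{Hadamard spaces}\label{sec:hadamard}
Our general reference is \cite{BH}. Let $X$ be a Hadamard space and let $\gamma_{xp}:[0,1]\to X$ be the constant speed geodesic from $x$ to $p$. Then
\begin{equation}\label{eq:convex}
 d(\gamma_{xp}(\theta),\gamma_{yq}(\theta))\leq(1-\theta)d(x,y)+\theta d(p,q).
\end{equation}
For $t\geq0$ let $c_t(x,p)$ be the point of $\gamma_{xp}$ at distance $\min\{t,d(x,p)\}$ from $x$.

\begin{lem}\label{lem:ct}
For all $x,y,p,q\in X$ and $t>0$ we have:
\begin{enumerate}
 \item[(i)] $d(c_t(x,p),c_t(y,q))\leq 2d(x,y)+2d(p,q)$;
 \item[(ii)] $d(c_t(p,x),c_t(p,y))\leq 2t\,d(x,y)/d(p,x)$ if $d(p,x),d(p,y)\geq t$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we may assume that $D:=d(x,p)\leq D':=d(y,q)$ and $D'>0$. Let $\theta:=\min\{1,t/D'\}$. By \eqref{eq:convex}, the point $\gamma_{xp}(\theta)$ is within $d(x,y)+d(p,q)$ of $c_t(y,q)$. Its distance to $c_t(x,p)$ is $\min\{t,D\}-\theta D\leq\theta(D'-D)\leq d(x,y)+d(p,q)$. For (ii) let $\theta:=t/d(p,x)$. Then $\gamma_{py}(\theta)$ is within $\theta d(x,y)$ of both $c_t(p,x)$ and $c_t(p,y)$.
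\end{proof}

We will use three further facts. First, a Lipschitz map from a subset of $\R^j$ to $X$ extends to $\R^j$ with the same Lipschitz constant \cite{LS}. Second, ultralimits of pointed Hadamard spaces are Hadamard spaces \cite[II.3.10]{BH}. Third, let $f:\R^j\to X$ be an isometric embedding. The union of all $j$-flats at finite Hausdorff distance from $f(\R^j)$, called the parallel set, is convex and splits isometrically as $Y\times\R^j$. These flats are exactly the sets $\{y\}\times\R^j$, and one can arrange that $f(a)=(y_0,a)$ for some $y_0\in Y$. See \cite[2.3.3]{KL} or \cite[II.2.12--II.2.15]{BH}. Consequently, every isometric embedding at bounded distance from $f$ has the form $a\mapsto(y,b+a)$.

\subsection{Integral currents in metric spaces}\label{sec:currents}
Let $X$ be complete. We recall some facts from \cite{AK}. The mass measure $\|W\|$ of an integral current is finite and concentrated on a $\sigma$-compact set. Mass is weakly lower semicontinuous. The integer rectifiable currents are complete with respect to mass, and such a current is integral if its boundary has finite mass. If $\varphi$ is $\lambda$-Lipschitz and $W\in\I_m(X)$, then $\M(\varphi_\#W)\leq\lambda^m\M(W)$. The current $\varphi_\#W$ depends only on the restriction of $\varphi$ to $\spt W$ and is supported in the closure of $\varphi(\spt W)$.

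Let $m\geq1$, let $\varrho:X\to\R$ be $1$-Lipschitz and put $v(r):=\|W\|(\{\varrho\leq r\})$. By the slicing theorem, for almost every $r$ the restriction $W\rstr\{\varrho\leq r\}$ is integral and
\begin{equation}\label{eq:slice}
 \bdry(W\rstr\{\varrho\leq r\})=(\bdry W)\rstr\{\varrho\leq r\}+\langle W,\varrho,r\rangle,\qquad \M(\langle W,\varrho,r\rangle)\leq v'(r).
\end{equation}

If $X$ is a Hadamard space and $\Phi:X\to X$ is $\lambda$-Lipschitz, $\lambda\geq1$, and moves points by at most $t$, then the geodesic homotopy gives
\begin{equation}\label{eq:homotopy}
 \Fill(T-\Phi_\#T)\leq(k+1)\lambda^kt\,\M(T)
\end{equation}
for every cycle $T\in\I_k(X)$. Similarly, in a Banach space the cone $\mathcal C_xZ$ with vertex $x$ over an $m$-cycle $Z$ supported in $B(x,t)$ is a filling of $Z$ in $B(x,t)$ of mass at most $(m+1)t\M(Z)$. It depends additively on $Z$. See \cite[Section 2]{Wen05} or \cite[Section 3]{BWY}.

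Finally, we need two results of Wenger, \cite[Theorem 1.2]{Wen05} and \cite[Section 4]{Wen11}. The first applies in particular to Hadamard spaces.

\begin{thm}\label{thm:wenger}
Let $X$ be a complete metric space.
\begin{enumerate}
 \item[(i)] If $X$ admits cone type inequalities for $\I_1(X),\dots,\I_k(X)$, then it admits isoperimetric inequalities of Euclidean type in the same dimensions.
 \item[(ii)] If $X$ admits an isoperimetric inequality of Euclidean type for $\I_m(X)$, then every cycle $T\in\I_m(X)$ has a filling $S$ with $\M(S)\leq2\Fill(T)$ and $\spt S\subset B(\spt T,C\M(T)^{1/m})$. Here $C$ depends only on $m$ and the isoperimetric constant.
\end{enumerate}
\end{thm}

\section{Property A for Hadamard spaces of bounded geometry}\label{sec:A}

Let $X$ be a Hadamard space of bounded geometry. Theorem~\ref{thm:A} is trivial for bounded spaces, so we assume that $X$ is unbounded. Rescale so that $r_0=1$ and choose a maximal $1$-separated set $\Gamma\subset X$. Let $N_R$ be the maximal number of points of $\Gamma$ in a ball of radius $R$.

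In the formulation of \cite{HR}, property A asks for the following, for all $r,\eps>0$: there are probability measures $\eta_x$ on $\Gamma$, supported within uniformly bounded distance of $x$, with $\|\eta_x-\eta_y\|_1<\eps$ whenever $d(x,y)\leq r$. We prove a quantitative version.

\begin{prop}\label{prop:A}
Let $r\geq1$ and $s\geq10r$. There are probability measures $\eta_x$ on $\Gamma\cap B(x,2s)$, $x\in X$, such that $\|\eta_x-\eta_y\|_1\leq Cr/\sqrt s$ whenever $d(x,y)\leq r$. The constant $C$ depends only on $N_2$.
\end{prop}

The idea is to walk towards $x$ from far away, making a random error at each step. At distance $D$ from the target, the steps towards $x$ and towards $y$ differ by $O(1/D)$. These differences are not summable, but their squares are. As in Kakutani's theorem on product measures \cite{Kak}, this suffices for the laws of the two walks to be close. We then average along the path, as in the usual proof of property A for trees.

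\begin{proof}
For $z\in X$ define $w_z\in\ell^2(\Gamma)$ by $w_z(q):=\max\{0,2-d(z,q)\}$. Then $\|w_z\|_2\geq1$ and $\|w_z-w_{z'}\|_2^2\leq2N_2d(z,z')^2$. Since the projection onto the unit ball is $1$-Lipschitz, the unit vectors $\xi_z:=w_z/\|w_z\|_2$ satisfy
\begin{equation}\label{eq:xi}
 1-\langle\xi_z,\xi_{z'}\rangle=\tfrac12\|\xi_z-\xi_{z'}\|_2^2\leq N_2\,d(z,z')^2.
\end{equation}
The walk towards $x$ is the Markov chain on $\Gamma$ which moves from $p$ to $q$ with probability $\xi_{c_3(p,x)}(q)^2$. Every step of positive probability satisfies
\begin{equation}\label{eq:step}
 d(p,x)-5\leq d(q,x)\leq\max\{d(p,x)-1,2\}.
\end{equation}
Fix a starting point $o\in\Gamma$. For $x$ with $d(o,x)>2s$ let $A_x:=\{q\in\Gamma:s\leq d(q,x)\leq2s\}$. For $q\in A_x$ let $m_x(q)$ be the probability that the walk towards $x$ visits $q$, and put $m_x:=0$ outside $A_x$. By \eqref{eq:step},
\begin{equation}\label{eq:mx}
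 \|m_x\|_1\geq\lfloor s/5\rfloor\geq s/10.
\end{equation}

Now let $x,y\notin B(o,2s)$ with $d(x,y)\leq r$. Stop both the walk towards $x$ and the walk towards $y$ when they first enter
\[
 U:=\{q\in\Gamma:d(q,x)<s-r\}.
\]
By \eqref{eq:step} this happens after a bounded number of steps, and afterwards the walks would not visit $A_x$ and $A_y$, respectively. Let $\Prob^p_x$ and $\Prob^p_y$ be the laws of the stopped paths started at $p$, and set
\[
 \alpha(p):=\sum_\zeta\sqrt{\Prob_x^p(\zeta)\Prob_y^p(\zeta)}\in[0,1],
\]
where $\zeta$ runs over all finite paths. Then $\alpha=1$ on $U$, and for $p\notin U$,
\[
 \alpha(p)=\sum_q\xi_{c_3(p,x)}(q)\,\xi_{c_3(p,y)}(q)\,\alpha(q).
\]
For such $p$, both $d(p,x)$ and $d(p,y)$ exceed $3$. Hence \eqref{eq:xi}, \eqref{eq:step} and Lemma~\ref{lem:ct}(ii) give
\[
 1-\alpha(p)\leq\frac{36N_2r^2}{d(p,x)^2}+\max\{1-\alpha(q):q\in\Gamma,\ d(q,x)\leq d(p,x)-1\}.
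\]
Iterating this inequality we obtain
\[
 1-\alpha(o)\leq36N_2r^2\sum_{i=0}^\infty\frac1{(s-r+i)^2}\leq\frac{45N_2r^2}{s}.
\]
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:tv}
 \|\Prob^o_x-\Prob^o_y\|_1\leq2\Big\|\sqrt{\Prob_x^o}-\sqrt{\Prob_y^o}\Big\|_2=2\sqrt{2-2\alpha(o)}\leq 19r\sqrt{N_2/s}.
\end{equation}

We have $m_x=\sum_\zeta\Prob_x^o(\zeta)\chi_{\zeta\cap A_x}$, and likewise for $y$. Along a stopped path the distance to the target drops by at least $1$ in each step. A path with $\Prob^o_x(\zeta)>0$ thus has at most $4r+2$ points in the symmetric difference of $A_x$ and $A_y$. A path with positive probability for either walk has at most $s+2r+1$ points in $A_y$. Therefore
\[
 \|m_x-m_y\|_1\leq4r+2+(s+2r+1)\|\Prob^o_x-\Prob^o_y\|_1.
\]
By \eqref{eq:mx} and \eqref{eq:tv}, the measures $\eta_x^o:=m_x/\|m_x\|_1$ satisfy the required estimate for $x,y\notin B(o,2s)$. Finally, let $o$ run through a sequence tending to infinity and let $\eta_x$ be the limit of $\eta^o_x$ along a fixed non-principal ultrafilter. This is a probability measure because $A_x$ is finite.
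\end{proof}

The passage to uniform local amenability is \cite[Proposition 3.2]{BNSWW}. We include the short argument.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Property A follows from Proposition~\ref{prop:A}. Let $r,\eps>0$ and choose a map $\kappa:X\to\Gamma$ moving points by at most $1$. Apply the proposition with $r+2$ in place of $r$. If $s$ is large enough then, for all $x\in X$,
\[
 \sum_{q\in\Gamma}\ \sup_{y\in B(x,r)}\eta_{\kappa(y)}(q)\leq1+N_{r+2}\frac{C(r+2)}{\sqrt s}<1+\eps.
\]
Given $\mu$, the sets $E_{q,\tau}:=\{y\in\spt\mu:\eta_{\kappa(y)}(q)>\tau\}$, $\tau>0$, have diameter at most $4s+2$, and
\[
 \sum_q\int_0^1\mu(B(E_{q,\tau},r))\,d\tau<(1+\eps)\mu(X)=(1+\eps)\sum_q\int_0^1\mu(E_{q,\tau})\,d\tau.
\]
So one of them is as required in Definition~\ref{def:ula}.
\end{proof}

We also record the following known fact, which was used in the introduction.

\begin{lem}\label{lem:asdim}
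A metric space $X$ of asymptotic dimension $n<\infty$ is uniformly locally amenable.
\end{lem}

\begin{proof}
Choose $l\in\N$ with $(1+\eps)^l>n+1$. Cover $X$ by $n+1$ families of uniformly bounded sets, the members of each family being more than $2lr$ apart. Given $\mu$, one family covers measure at least $\mu(X)/(n+1)$. It has a member $A$ with $0<\mu(B(A,lr))\leq(n+1)\mu(A)$. One of the sets $E=B(A,ir)$, $0\leq i<l$, is then as required.
\end{proof}

\section{Linear isoperimetric inequalities}\label{sec:linear}

In this section we prove Theorem~\ref{thm:linear}. Suppose that a chain lies approximately in the parallel set of a $j$-flat. We cut it into bounded pieces, creating little new boundary, and move it towards the flat for a long but bounded time. Pieces which start near the flat are pushed into it and vanish. Each remaining piece travels along almost parallel geodesics, and so comes to lie approximately in the parallel set of a $(j+1)$-flat. This allows a downward induction on $j$. The way in which amenability produces flat directions one at a time is reminiscent of the theorem of Adams and Ballmann \cite{AB}.

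We begin with the cutting. The exhaustion argument in the proof comes from \cite{BNSWW}.

\begin{lem}\label{lem:cut}
Let $X$ be complete and uniformly locally amenable, and let $\eta>0$. There exists $s'>0$ such that every $V\in\I_{k+1}(X)$ is a sum $V=V_0+V_1+\dots+V_l$ of integral currents with the following properties:
\begin{enumerate}
 \item[(i)] $\spt V_i\subset\spt V$ and $\diam(\spt V_i)\leq s'$ for $i\geq1$;
 \item[(ii)] $\M(V_0)\leq\eta\M(V)$ and $\sum_{i\geq1}\M(V_i)\leq\M(V)$;
 \item[(iii)] $\sum_{i\geq1}\M(\bdry V_i)\leq\M(\bdry V)+\eta\M(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\eta<1$ and $V\neq0$. Let $s$ be given by Definition~\ref{def:ula} for $r=5$ and $\eps=\eta/2$. Choose a compact set $K$ with $\|V\|(K)\geq(1-\eps)\M(V)$. Let $\mu_1$ be the image of $\|V\|\rstr K$ under a Borel map which has finite range and moves points by at most $1$.

As long as $\mu_i\neq0$, choose $E_i\subset\spt\mu_i$ with $\diam E_i\leq s$ and $\mu_i(B(E_i,5))<(1+\eps)\mu_i(E_i)$, and let $\mu_{i+1}$ be the restriction of $\mu_i$ to $X\setminus B(E_i,5)$. The process ends with finite sets $E_1,\dots,E_l$ which are more than $5$ apart. Their union $E$ satisfies
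\[
 \|V\|(B(E,1))\geq\mu_1(E)\geq\frac{\mu_1(X)}{1+\eps}\geq(1-\eta)\M(V).
\]
By \eqref{eq:slice} there is $\tau\in(1,2)$ such that $V':=V\rstr B(E,\tau)$ is integral and $\M(\bdry V')\leq\M(\bdry V)+\eta\M(V)$. The sets $B(E_i,\tau)$ are at positive distance from each other. Hence the currents $V_i:=V\rstr B(E_i,\tau)$ are integral and $\sum_{i\geq1}\M(\bdry V_i)=\M(\bdry V')$. Put $V_0:=V-V'$ and $s':=s+4$.
\end{proof}

For the rest of the section $X$ is a Hadamard space and $k\geq1$. We write $B^j(n)$ for the closed ball of radius $n$ about the origin in $\R^j$. The distortion of a map $f$ from a subset of $\R^j$ to $X$ is the supremum of $\big|d(f(a),f(b))-|a-b|\big|$. Such maps need not be continuous.

\begin{defn}
Let $j\geq0$, $s>0$ and $n\in\N$. A set $A\subset X$ is $(j,s,n)$-split if there are maps $f_x:B^j(n)\to X$, $x\in A$, of distortion at most $1/n$ such that
\[
 f_x(0)=x\quad\text{and}\quad d(f_x(a),f_y(a))\leq s\qquad\text{for all $x,y\in A$ and $a\in B^j(n)$.}
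\]
\end{defn}

For $j=0$ this only says that $\diam A\leq s$. Set $\lambda:=2+4\sqrt k$. To a $2\sqrt k$-Lipschitz map $\pi:X\to X$ we associate the maps
\[
 \varphi_t(z):=c_t(z,\pi(z)),\qquad t\geq0.
\]
Each $\varphi_t$ moves points by at most $t$, and is $\lambda$-Lipschitz by Lemma~\ref{lem:ct}(i).

\begin{lem}\label{lem:flow}
Let $0\leq j\leq k$, $s>0$ and $m\in\N$. There exists $n\in\N$ with the following property. For every non-empty $(j,s,n)$-split set $A$ there are a $\sqrt k$-Lipschitz map $u:X\to\R^j$ and a $2$-Lipschitz map $\psi:\R^j\to X$ such that the following holds for $\pi:=\psi\circ u$ and all $s'>0$. If $A'\subset A$ satisfies
\[
 \diam A'\leq s'\quad\text{and}\quad d(x,\pi(x))\geq2m\quad\text{for all $x\in A'$,}
\]
then the closure of $\varphi_m(A')$ is $(j+1,\lambda(s'+2),m)$-split.
\end{lem}

\begin{proof}
Let $n\geq m$, let $A$ be $(j,s,n)$-split with maps $f_x$, and fix $o\in A$. Define the coordinates of $u$ by
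\[
 u_i(z):=n-d(z,f_o(ne_i)),\qquad i=1,\dots,j.
\]
The restriction of $f_o$ to $B^j(n)\cap n^{-1}\Z^j$ is $2$-Lipschitz. Let $\psi$ be a $2$-Lipschitz extension of it to $\R^j$. (If $j=0$ then $\pi$ is the constant map $o$.) For $x\in A$ define
\[
 g_x:B^{j+1}(m)\to X,\qquad g_x(a,\tau):=\varphi_{m+\tau}(f_x(a)).
\]
We claim that for some $n$, and all choices of $A$, $f_x$, $o$ and $\psi$, we have:
\begin{enumerate}
 \item[(a)] $d(f_x(a),f_{x'}(a))\leq d(x,x')+1$ for all $x,x'\in A$ and $a\in B^j(m)$;
 \item[(b)] $g_x$ has distortion at most $1/(2m)$ whenever $d(x,\pi(x))\geq2m$.
\end{enumerate}

Suppose not. For each $n\geq m$ choose a counterexample $A_n$ with base point $o_n$, and let $X_\omega$ be an ultralimit of the pointed spaces $(X,o_n)$. The maps $u,\psi,\pi,\varphi_t$ belonging to $A_n$ are uniformly Lipschitz and have ultralimits, which we denote by the same letters. Limits of geodesics are geodesics, so $\varphi_t(z)=c_t(z,\pi(z))$ also holds in $X_\omega$.

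For each sequence $x=(x_n)$ with $x_n\in A_n$, the maps $f_{x_n}$ converge to an isometric embedding $f_x:\R^j\to X_\omega$. It is within distance $s$ of $f_o$, where $o=(o_n)$, and we have $\psi=f_o$. Let $Y\times\R^j\subset X_\omega$ be the parallel set of $f_o$. By Section~\ref{sec:hadamard},
\[
 f_o(a)=(y_o,a)\quad\text{and}\quad f_x(a)=(y_x,b_x+a)
\]
for suitable $y_o,y_x\in Y$ and $b_x\in\R^j$. In particular, $d(f_x(a),f_{x'}(a))$ does not depend on $a$.

Next, $u_i(y_o,a)=\lim_n(n-|ne_i-a|)=a_i$. As $u_i$ is $1$-Lipschitz, comparison with the point $(y_o,a+\rho e_i)$ gives
\[
 |u_i(y,a)-a_i-\rho|\leq\sqrt{d(y,y_o)^2+\rho^2}
\]
for all $y\in Y$ and $\rho\in\R$. Letting $\rho\to\pm\infty$ we find $u(y,a)=a$. Hence
\[
 \pi(y,a)=(y_o,a)\quad\text{and}\quad\varphi_t(y,a)=(c_t(y,y_o),a).
\]
If $d(x_n,\pi(x_n))\geq2m$ for $\omega$-almost all $n$, then $d(y_x,y_o)\geq2m$. In this case the limit of the maps $g_{x_n}$ is the isometric embedding
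\[
 (a,\tau)\mapsto(c_{m+\tau}(y_x,y_o),b_x+a)
\]
of $B^{j+1}(m)$. One of (a) and (b) fails for $\omega$-almost all $n$. The failure is witnessed by at most two points of $A_n$ and at most two parameters in a fixed compact ball. The maps $f_{x_n}$ and $g_{x_n}$ are uniformly Lipschitz up to additive errors tending to $0$, so we may pass to the limit of the witnesses. This contradicts what we have just shown and proves the claim.

Now let $A'$ be as in the statement. For $z$ in the closure of $\varphi_m(A')$ choose $x\in A'$ with $d(z,\varphi_m(x))\leq1/(2m)$. Let $f'_z$ be the map $g_x$ with its value at the origin changed from $\varphi_m(x)$ to $z$. By (b), $f'_z$ has distortion at most $1/m$. By (a), any two of these maps are within $\lambda(s'+1)+1\leq\lambda(s'+2)$ of each other.
\end{proof}

In the next proposition it is essential that $C$ does not depend on $s$.

\begin{prop}\label{prop:induction}
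Suppose that $X$ is uniformly locally amenable and $k\geq\asrk(X)$. For every $j\in\{0,\dots,k+1\}$ and $\eps>0$ there exists $C\geq1$ with the following property. For every $s>0$ there is $n\in\N$ such that
\begin{equation}\label{eq:absorb}
 \Fill(\bdry V)\leq C\,\M(\bdry V)+\eps\,\M(V)
\end{equation}
for all $V\in\I_{k+1}(X)$ whose support is $(j,s,n)$-split.
\end{prop}

\begin{proof}
Let $j=k+1$. For some $n$ there is no map $B^{k+1}(n)\to X$ of distortion at most $1/n$. Otherwise the images, rescaled by $1/n$, would converge to $B^{k+1}(1)$, contrary to $\asrk(X)\leq k$. For this $n$ only the empty set is split, and there is nothing to prove.

Now let $j\leq k$, assume the statement for $j+1$, and let $\eps>0$. We choose constants in the following order.
\begin{enumerate}
 \item $\eps':=\eps/(3\lambda^{2k+2})$, and $C'\geq1$ is the constant for $j+1$ and $\eps'$.
 \item $\eta:=\eps'/C'$, and $s'$ is given by Lemma~\ref{lem:cut}.
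 \item $m\in\N$ is such that \eqref{eq:absorb} holds with $C'$ and $\eps'$ for all currents whose support is $(j+1,\lambda(s'+2),m)$-split.
 \item $t:=2m+\lambda(s'+m)$ and $C:=\lambda^{2k+2}C'+(k+1)\lambda^{2k}(m+t)$.
\end{enumerate}
Given $s>0$, let $n$ be as in Lemma~\ref{lem:flow}. Let $V\neq0$ have $(j,s,n)$-split support, and let $\pi=\psi\circ u$ be the map which that lemma provides for $A=\spt V$. The map $\Phi:=\varphi_t\circ\varphi_m$ is $\lambda^2$-Lipschitz and moves points by at most $m+t$. Write $V=V_0+\dots+V_l$ as in Lemma~\ref{lem:cut}. We claim that for $i\geq1$,
\begin{equation}\label{eq:piece}
 \Fill(\bdry\Phi_\#V_i)\leq\lambda^{2k+2}\big(C'\M(\bdry V_i)+\eps'\M(V_i)\big).
\end{equation}

Suppose first that $d(x,\pi(x))\geq2m$ for all $x\in\spt V_i$. By Lemma~\ref{lem:flow}, the support of $\varphi_{m\#}V_i$ is $(j+1,\lambda(s'+2),m)$-split. By the choice of $m$,
\[
 \Fill(\bdry\varphi_{m\#}V_i)\leq C'\lambda^k\M(\bdry V_i)+\eps'\lambda^{k+1}\M(V_i).
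\]
Pushing fillings forward by $\varphi_t$ gives \eqref{eq:piece}.

Suppose next that $d(x,\pi(x))<2m$ for some $x\in\spt V_i$. Every $z\in\varphi_m(\spt V_i)$ is within $s'+m$ of $x$. Since $z\mapsto d(z,\pi(z))$ is $\lambda$-Lipschitz, we get $d(z,\pi(z))\leq t$, that is, $\varphi_t(z)=\pi(z)$. Thus $\Phi=\psi\circ u\circ\varphi_m$ on $\spt V_i$. As $j\leq k$, we have $\I_{k+1}(\R^j)=0$ and hence $\Phi_\#V_i=0$. This proves \eqref{eq:piece}.

We sum \eqref{eq:piece} over $i$ and fill $\bdry\Phi_\#V_0$ by $\Phi_\#V_0$. This yields
\begin{align*}
 \Fill(\Phi_\#\bdry V)&\leq\lambda^{2k+2}\big(C'\M(\bdry V)+(C'\eta+\eps'+\eta)\M(V)\big)\\
 &\leq\lambda^{2k+2}C'\M(\bdry V)+\eps\M(V).
\end{align*}
By \eqref{eq:homotopy} we also have $\Fill(\bdry V-\Phi_\#\bdry V)\leq(k+1)\lambda^{2k}(m+t)\M(\bdry V)$. Adding the two estimates gives \eqref{eq:absorb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
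Proposition~\ref{prop:induction} with $j=0$ and $\eps=1/2$ gives a constant $C$ such that
\begin{equation}\label{eq:half}
 \Fill(\bdry V)\leq C\,\M(\bdry V)+\tfrac12\M(V)
\end{equation}
for all $V\in\I_{k+1}(X)$ of bounded support. Let $V$ be arbitrary and fix $o\in X$. By \eqref{eq:slice} there are radii $r_i\to\infty$ such that $V^i:=V\rstr B(o,r_i)$ is integral and $\limsup_i\M(\bdry V^i)\leq\M(\bdry V)$. Since $\Fill(\bdry V)\leq\Fill(\bdry V^i)+\M(V-V^i)$ and $\M(V-V^i)\to0$, inequality \eqref{eq:half} holds for $V$ as well.

Let $T\in\I_k(X)$ be a cycle. Its filling volume is finite by Theorem~\ref{thm:wenger}(i). Taking the infimum in \eqref{eq:half} over all fillings $V$ of $T$, we obtain $\Fill(T)\leq2C\M(T)$.
\end{proof}

Together with Theorem~\ref{thm:A}, this proves Theorem~\ref{thm:main}.

\section{A deformation theorem for integral currents}\label{sec:deformation}

From now on $X$ is a complete quasiconvex metric space which admits isoperimetric inequalities of Euclidean type for $\I_1(X),\dots,\I_k(X)$. The letter $C$ denotes varying constants which depend only on $k$ and on the constants in these hypotheses. For a suitable such constant $C_0$, fixed after Lemma~\ref{lem:Lambda}, we set
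\[
 \Psi(s):=s^{-(k+1)}\FV_{k+1}(C_0s^k).
\]
This function is bounded, and \eqref{eq:subeucl} says that it tends to $0$ as $s\to\infty$.

\begin{prop}\label{prop:deform}
Let $W\in\I_{k+1}(X)$, $s>0$ and $H\geq1$. Suppose that for every integer $i\geq0$ the set $\spt W$ can be covered by at most $e^{(i+1)H}$ balls of radius $2^{-i}s$. Then
\[
 \Fill(\bdry W)\leq CH^ks\,\M(\bdry W)+CH^{k+1}\Psi(s)\,\M(W).
\]
\end{prop}

The idea of deforming a filling, so as to get a term which can be absorbed, is Peteranderl's \cite{Pet}. His estimate concerns Hadamard spaces and has constants depending on the Nagata dimension, whereas ours depends only on the logarithms of covering numbers. Simplicial approximation on a sequence of scales is also used in \cite{BWY, LSU}.

For a set $A$ let $\mathcal S_m(A)$ be the free abelian group on the tuples $(x_0,\dots,x_m)\in A^{m+1}$, called simplices, with the usual boundary. We write $|c|$ for the sum of the absolute values of the coefficients of a chain $c$. We write $x*c$ for the chain obtained by inserting $x$ as first vertex of every simplex. All complexes are augmented: $\mathcal S_{-1}(A)=\Z$ is generated by the empty tuple, $\I_{-1}(X):=\Z$, and $\bdry W:=W(1)$ for $W\in\I_0(X)$. Then $\bdry(x*c)=c-x*\bdry c$ in all degrees.

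\begin{lem}\label{lem:Lambda}
There is a chain map $\Lambda:\mathcal S_m(X)\to\I_m(X)$, $-1\leq m\leq k+1$, equal to the identity in degree $-1$, with the following property. If the vertices of $\Delta=(x_0,\dots,x_m)$ are at most $\rho$ apart, then
\[
 \M(\Lambda\Delta)\leq C\rho^m\quad\text{and}\quad\spt(\Lambda\Delta)\subset B(x_0,C\rho).
\]
If $m=k+1$ then also $\M(\Lambda\Delta)\leq2\FV_{k+1}(C\rho^k)$.
\end{lem}

\begin{proof}
Send $(x)$ to the Dirac current at $x$, and $(x,y)$ to the current of a curve from $x$ to $y$ of length at most $Qd(x,y)$. For $m\geq2$ let $\Lambda\Delta$ be the filling of the cycle $\Lambda\bdry\Delta$ given by Theorem~\ref{thm:wenger}(ii). The estimates follow by induction on $m$.
\end{proof}

We fix $C_0$ so that the last bound equals $2s^{k+1}\Psi(s)$ for $\rho=4s$.

Let $K\subset X$ be compact and let $g$ be a random Borel map from $K$ to a finite set. We say that $g$ has rate $L$ if, for all $m\geq1$ and all $W\in\I_m(X)$ supported in $K$, the currents $W_x:=W\rstr g^{-1}(x)$ are almost surely integral and
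\[
 \E\sum_x\M(\bdry W_x)\leq\M(\bdry W)+L\,\M(W).
\]
If $g$ and $g'$ are independent and have rates $L$ and $L'$, then the pair $(g,g')$ has rate $L+L'$, as one sees by cutting twice.

The next construction is Bartal's \cite{Bar}. It depends on finitely many random radii. Restriction to a ball is a weak limit of multiplications by Lipschitz cut-off functions. So the iterated restrictions and boundaries below, and their masses, depend measurably on these radii.

\begin{lem}\label{lem:random}
Suppose $K$ is covered by balls $B(x_1,\sigma),\dots,B(x_N,\sigma)$ with distinct centers. Then there is a random map $g:K\to\{x_1,\dots,x_N\}$ of rate $4\sigma^{-1}\log(2N)$ which moves points by at most $2\sigma$.
\end{lem}

\begin{proof}
Let $\theta:=\sigma^{-1}\log(2N)$. Choose independent radii $r_1,\dots,r_N\in[\sigma,2\sigma]$ with probability density $p(r)$ proportional to $e^{-\theta r}$. Then $p'=-\theta p$ and $p(2\sigma)=\theta/(2N-1)\leq\theta/N$. Put $g(z):=x_i$ for the first $i$ with $d(z,x_i)\leq r_i$.

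Condition on $r_1,\dots,r_{i-1}$. Let $U$ be the restriction of $W$ to the complement of the first $i-1$ balls, which by induction is almost surely integral, and let $v(r):=\|U\|(B(x_i,r))$. By \eqref{eq:slice}, splitting $U$ into $W_{x_i}=U\rstr B(x_i,r_i)$ and the rest increases the total boundary mass by at most $2v'(r_i)$. Integration by parts gives
\[
 \E\,v'(r_i)\leq p(2\sigma)v(2\sigma)+\theta\int_\sigma^{2\sigma}v(r)p(r)\,dr\leq\frac\theta N\M(W)+\theta\,\E\,\M(W_{x_i}).
\]
Since $\sum_i\M(W_{x_i})=\M(W)$, the expected total increase is at most $4\theta\M(W)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
The set $K:=\spt W$ is closed and totally bounded, hence compact.

\emph{Step 1: Simplicial approximation.} Let $\mathbf g=(g_0,\dots,g_{k+1})$ be a list of Borel maps from $K$ to a finite set $A$. For $U\in\I_m(X)$ supported in $K$, where $0\leq m\leq k+1$, write $U_x:=U\rstr g_m^{-1}(x)$. Call $U$ admissible if all $U_x$ are integral and all $\bdry U_x$ are admissible. In degree $-1$ everything is admissible. The admissible currents form a subcomplex, and $U_x$ is admissible if $U$ is.

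Let $P=P_{\mathbf g}$ be the identity in degree $-1$, and define recursively, for admissible $U$,
\[
 PU:=\sum_{x\in A}x*P(\bdry U_x)\in\mathcal S_m(A).
\]
By induction $P$ is additive and $\bdry PU=\sum_xP(\bdry U_x)=P\bdry U$. Additivity also shows that for every map $f:A\to A'$, a $\mathbf g$-admissible current $U$ is $(f\circ\mathbf g)$-admissible and
\begin{equation}\label{eq:natural}
 P_{f\circ\mathbf g}U=f_\#P_{\mathbf g}U.
\end{equation}
Put $\M_m(U):=\M(U)$ and $\M_l(U):=\sum_x\M_l(\bdry U_x)$ for $0\leq l<m$. Then
\[
 |PU|=\sum_x|PU_x|\leq\M_0(U).
\]
If the $g_m$ are independent random maps of rate $L$, then each given $U$ is almost surely admissible. Since the $\bdry U_x$ are cycles, induction gives
\begin{equation}\label{eq:expect}
 \E\,\M_l(U)\leq L^{m-l-1}\big(\M(\bdry U)+L\,\M(U)\big),\qquad0\leq l<m.
\end{equation}

\emph{Step 2: A homotopy in a Banach space.} Suppose that $A\subset X$ and that all $g_m$ move points by at most $2\sigma$. Then $\spt U_x\subset\spt U\cap B(x,2\sigma)$. By induction, the vertices of any simplex of $PU$ lie within $2\sigma$ of a single point of $\spt U$.

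Embed $X$ isometrically in the Banach space $L^\infty(X)$ of bounded functions on $X$. Put $h:=0$ in degree $-1$ and
\[
 hU:=\sum_{x\in A}\mathcal C_x\big(U_x-\Lambda PU_x-h\bdry U_x\big)\in\I_{m+1}(L^\infty(X)).
\]
We check by induction that $h$ is additive, that $\spt hU\subset B(\spt U,C\sigma)$, and that
\begin{equation}\label{eq:h}
 \bdry hU+h\bdry U=U-\Lambda PU,\qquad\M(hU)\leq C\sum_{l=0}^m\sigma^{m-l+1}\M_l(U).
\end{equation}
Indeed, the identity in degree $m-1$, applied to $\bdry U_x$, shows that the argument of $\mathcal C_x$ is a cycle. Summing these cycles over $x$ gives the identity in degree $m$. The cycle with index $x$ is supported in $B(x,C\sigma)$. This gives the assertion on supports, as well as
\[
 \M(hU)\leq C\sigma\Big(\M(U)+\sigma^m\M_0(U)+\sum_x\M(h\bdry U_x)\Big),
\]
and the mass bound follows.

\emph{Step 3: Passing between scales.} Let $T:=\bdry W$, $\sigma_i:=2^{-i}s$ and $L_i:=8(i+1)H/\sigma_i$. By Lemma~\ref{lem:random} there are mutually independent random maps $g^i_m$, for $i\geq0$ and $0\leq m\leq k+1$, such that $g_m^i$ has rate $L_i$ and moves points by at most $2\sigma_i$. Let $P_i$ and $h_i$ be the operators belonging to the list $(g^i_m)_m$. From \eqref{eq:expect}, \eqref{eq:h} and Lemma~\ref{lem:Lambda} we get
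\begin{align}
 \E\,\M(\Lambda P_0W)&\leq2s^{k+1}\Psi(s)L_0^k\big(\M(T)+L_0\M(W)\big),\label{eq:top}\\
 \E\,\M(h_iT)&\leq C\sigma_i(i+1)^kH^k\M(T).\label{eq:hi}
\end{align}

Now apply Step 1 to $T$ and the list of pairs $(g^i_m,g^{i+1}_m)_m$. We obtain a cycle $z_i\in\mathcal S_k(X\times X)$ with $\E|z_i|\leq(L_i+L_{i+1})^k\M(T)$. By \eqref{eq:natural} its two projections are $P_iT$ and $P_{i+1}T$. Let $b_i$ be the image of $z_i$ under the prism operator
\[
 ((x_0,y_0),\dots,(x_k,y_k))\mapsto\sum_{l=0}^k(-1)^l(x_0,\dots,x_l,y_l,\dots,y_k).
\]
Then $\bdry b_i=P_{i+1}T-P_iT$ and $|b_i|\leq(k+1)|z_i|$. As in Step 2, the vertices of each simplex of $b_i$ lie within $2\sigma_i$ of a single point. Hence
\begin{equation}\label{eq:bi}
 \E\,\M(\Lambda b_i)\leq C\sigma_i(i+1)^kH^k\M(T).
\end{equation}

The right-hand sides of \eqref{eq:hi} and \eqref{eq:bi} have sum at most $CsH^k\M(T)$ over all $i$. Using also \eqref{eq:top} and the boundedness of $\Psi$, we can fix an outcome for which all of the above is defined, $\M(h_iT)\to0$, and
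\[
 \M(\Lambda P_0W)+\sum_{i=0}^\infty\M(\Lambda b_i)\leq CH^ks\,\M(T)+CH^{k+1}\Psi(s)\M(W).
\]
The currents $S_n:=\Lambda P_0W+\sum_{i<n}\Lambda b_i\in\I_{k+1}(X)$ converge in mass to an integer rectifiable current $S$ in $X$ whose mass obeys the same bound. Their boundaries $\bdry S_n=\Lambda P_nT=T-\bdry h_nT$ converge weakly to $T$ in $L^\infty(X)$. They also do so in $X$, because Lipschitz functions extend. Thus $\bdry S=T$, and $S$ is the desired integral filling.
\end{proof}

\section{Almost linear isoperimetric inequalities and the proof of Theorem~\ref{thm:log}}\label{sec:log}

To apply Proposition~\ref{prop:deform} we need fillings with a lower density bound up to the boundary. We obtain them from Ekeland's variational principle, which is used for interior density bounds in \cite[Section 10]{AK}. In this section $C_\beta$ denotes varying constants which may also depend on $\beta$.

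\begin{lem}\label{lem:key}
Let $T\in\I_k(X)$ be a cycle with $F:=\Fill(T)>0$. Let $\beta>1$ and $a>0$ be such that
\begin{equation}\label{eq:hyp}
 \Fill(Z)^{1-\frac1\beta}\leq a\,\M(Z)\quad\text{for all $k$-cycles $Z$ with $\Fill(Z)\leq F$.}
\end{equation}
Put $R:=F/\M(T)$ and $\Theta:=aF^{1/\beta}$, so that $R\leq\Theta$. Then for all $s\in(0,R]$,
\begin{equation}\label{eq:key}
 1\leq C_\beta\Big(\ell^k\,\frac sR+\ell^{k+1}\Psi(s)\Big),\qquad\text{where }\ \ell:=\log\frac{2\Theta}s.
\end{equation}
\end{lem}

\begin{proof}
For $W\in\I_{k+1}(X)$ let
\[
 J(W):=\M(W)+2\Fill(T-\bdry W)+s\,\M(\bdry W),
\]
and put $J:=\infty$ on all other integer rectifiable $(k+1)$-currents. The middle term is Lipschitz on $\I_{k+1}(X)$ with respect to mass, so $J$ is lower semicontinuous. Some filling of $T$ has $J\leq F+2s\M(T)$. Ekeland's principle \cite{Eke} therefore gives $W$ with $J(W)\leq F+2s\M(T)$ and
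\begin{equation}\label{eq:ekeland}
 J(W)\leq J(W')+\tfrac12\M(W-W')\quad\text{for all $W'$.}
\end{equation}
Since $\M(W)+\Fill(T-\bdry W)\geq F$ and $s\leq R$, we have
\begin{equation}\label{eq:W}
 \M(W)\leq3F,\qquad\Fill(T-\bdry W)+s\,\M(\bdry W)\leq2s\,\M(T).
\end{equation}

Fix $x\in\spt W$ and write $B:=B(x,\rho)$, $v(\rho):=\|W\|(B)$ and $Z:=\bdry(W\rstr B)$. For almost every $\rho>0$ we can test \eqref{eq:ekeland} in two ways. Taking $W'=W-W\rstr B+S$, where $S$ is any filling of $Z$, gives $v\leq3\Fill(Z)$. Taking $W'=W-W\rstr B$ and using \eqref{eq:slice} gives
\[
 0\leq-v+2v+s\big(v'-\|\bdry W\|(B)\big)+\tfrac12v,
\]
and hence $\M(Z)\leq\|\bdry W\|(B)+v'\leq2v'+2v/s$.

As long as $v(\rho)\leq F$, hypothesis \eqref{eq:hyp} applies to $Z$ and yields $v^{1-1/\beta}\leq6a(v'+v/s)$. For the non-decreasing function $w:=v^{1/\beta}$ this reads $1\leq6a(\beta w'+w/s)$. Integrating over $(0,\rho)$ we conclude that
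\[
 \|W\|(B(x,\rho))\geq\min\Big\{F,\Big(\frac{\rho}{6(\beta+1)a}\Big)^\beta\Big\}\quad\text{for $0<\rho\leq s$.}
\]
For $\sigma\leq s$, a subset of $\spt W$ whose points are more than $\sigma$ apart therefore has at most $3(12(\beta+1)\Theta/\sigma)^\beta$ elements. So Proposition~\ref{prop:deform} applies with $H=C_\beta\ell$. Together with \eqref{eq:W} it gives
\[
 F\leq\Fill(T-\bdry W)+\Fill(\bdry W)\leq C_\beta\big(\ell^ks\,\M(T)+\ell^{k+1}\Psi(s)F\big).
\]
Dividing by $F$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
We first show that every exponent greater than $1$ is admissible. Fix $\beta\geq k+1$. For $v>0$ let $a(v)$ be the supremum of $\Fill(Z)^{1-1/\beta}/\M(Z)$ over all non-zero $k$-cycles $Z$ with $\Fill(Z)\leq v$, or $0$ if there are none. It is finite by the isoperimetric inequality of Euclidean type.

If $a(v)>0$, choose such a cycle $T$ whose quotient is at least $a(v)/2$. Lemma~\ref{lem:key} applies with $a=a(v)$, and we have $\Theta\leq2R$. Take $s=\theta R$, where $\theta\in(0,1)$ is so small that $C_\beta\theta(\log(4/\theta))^k\leq1/2$ for the constant in \eqref{eq:key}. Then \eqref{eq:key} bounds $\Psi(\theta R)$ from below by a positive constant independent of $v$. By \eqref{eq:subeucl} it follows that $R\leq R_\beta$, with $R_\beta$ independent of $v$. If $F\geq1$ then $a(v)\leq2RF^{-1/\beta}\leq2R_\beta$, and otherwise $a(v)\leq2a(1)$.

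Thus $a(v)$ is bounded, which means that $\FV_{k+1}(r)=O(r^{\beta/(\beta-1)})$. Since $\beta$ can be arbitrarily large,
\begin{equation}\label{eq:decay}
 \Psi(s)=O(s^{-\gamma})\quad\text{as $s\to\infty$, for every $\gamma<1$.}
\end{equation}

Now let $\delta>0$, let $T$ be a $k$-cycle of large mass $M$, and put $R:=\Fill(T)/M$ and $s:=(\log M)^{k+1+\delta}$. Suppose that $R\geq s$. By the inequality of Euclidean type, \eqref{eq:hyp} holds with $\beta=k+1$ and $a=C$. Then $\Theta\leq CM^{1/k}$, and so $\ell\leq C\log M$. By \eqref{eq:decay}, the term $\ell^{k+1}\Psi(s)$ tends to $0$ as $M\to\infty$. For all sufficiently large $M$, inequality \eqref{eq:key} therefore gives
\[
 R\leq C\ell^ks\leq C(\log M)^{2k+1+\delta}.
\]
This bound on $R$ also holds if $R<s$. Cycles of bounded mass are covered by the inequality of Euclidean type, so the first assertion is proved. The second follows from it by Theorem~\ref{thm:wenger}(i) and \cite[Theorem 1.2]{Wen11}.
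\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S.~Adams, W.~Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).

\bibitem{AK} L.~Ambrosio, B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).

\bibitem{Bar} Y.~Bartal, \emph{Probabilistic approximation of metric spaces and its algorithmic applications}, Proc. 37th FOCS (1996).

\bibitem{BWY} G.~Basso, S.~Wenger, R.~Young, \emph{Undistorted fillings in subsets of metric spaces}, Adv. Math. 423 (2023).

\bibitem{BCGO1} M.~Blufstein, V.~Chepoi, H.~Gui, D.~Osajda, \emph{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem{BCGO2} M.~Blufstein, V.~Chepoi, H.~Gui, D.~Osajda, \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.

\bibitem{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BNSWW} J.~Brodzki, G.~Niblo, J.~\v{S}pakula, R.~Willett, N.~Wright, \emph{Uniform local amenability}, J. Noncommut. Geom. 7 (2013).

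\bibitem{DLPS} C.~Dru\c{t}u, U.~Lang, P.~Papasoglu, S.~Stadler, \emph{Minimal tetrahedra and an isoperimetric gap theorem in non-positive curvature}, arXiv:2502.03389.

\bibitem{Eke} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{GL} T.~Goldhirsch, U.~Lang, \emph{Characterizations of higher rank hyperbolicity}, arXiv:2112.15565.

\bibitem{Gro83} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{HR} N.~Higson, J.~Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. 519 (2000).

\bibitem{Isl} H.~Isleifsson, \emph{Linear isoperimetric inequality for homogeneous Hadamard manifolds}, arXiv:2203.09166.

\bibitem{Kak} S.~Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. 49 (1948).

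\bibitem{Kle} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

\bibitem{KL} B.~Kleiner, B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem{Lang} U.~Lang, \emph{Higher-dimensional linear isoperimetric inequalities in hyperbolic groups}, Int. Math. Res. Not. (2000).

\bibitem{LS} U.~Lang, V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997).

\bibitem{LSU} U.~Lang, S.~Stadler, D.~Urech, \emph{Isoperimetric inequalities in Hadamard spaces of asymptotic rank two}, arXiv:2506.04882.

\bibitem{Leu} E.~Leuzinger, \emph{Optimal higher-dimensional Dehn functions for some CAT(0) lattices}, Groups Geom. Dyn. 8 (2014).

\bibitem{Pap} P.~Papasoglu, \emph{Cheeger constants of surfaces and isoperimetric inequalities}, Trans. Amer. Math. Soc. 361 (2009).

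\bibitem{Pet} J.~W.~Peteranderl, \emph{Linear isoperimetric filling inequalities in Hadamard spaces at and above the asymptotic rank}, arXiv:2608.26059.

\bibitem{Sta} S.~Stadler, \emph{CAT(0) spaces without linear filling at the asymptotic rank}, arXiv:2609.33633.

\bibitem{Wen05} S.~Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005).

\bibitem{Wen11} S.~Wenger, \emph{The asymptotic rank of metric spaces}, Comment. Math. Helv. 86 (2011), 247--275.

\bibitem{Yu} G.~Yu, \emph{The coarse Baum-Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).

\end{thebibliography}

\end{document}
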